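\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}

\title{Rigidity and uniqueness of cylindrical singularities\\
in fully nonlinear curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

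\begin{document}
\maketitle

\begin{abstract}
In this paper, we extend the rigidity theorem of Colding--Ilmanen--Minicozzi and the uniqueness theorem of Colding--Minicozzi from the mean curvature flow to fully nonlinear curvature flows of degree one. Namely, a self-shrinker close to $S^{n-k}\times\R^k$ on a large ball is a round cylinder, and if every blowup at a singular point is a round cylinder, then all these cylinders have the same axis. The speed is not assumed to be convex or concave, and no monotonicity formula is used.
\end{abstract}

\tableofcontents

\section{Introduction}

An $F$-flow is a family of closed domains $\KK_t\subset\R^{n+1}$ whose boundaries move with outer normal velocity $-F(\lambda)$, where $\lambda=(\lambda_1,\dots,\lambda_n)$ are the principal curvatures. We fix $1\le k\le n-1$ and set $m=n-k$. Let $\one=(1,\dots,1)$, and let $e=(0,\dots,0,1,\dots,1)$ have $k$ zeros and $m$ ones. The speed $F$ is defined on a symmetric cone $\Gamma\subset\R^n$ containing $\one$, and is subject to the following conditions.
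\begin{itemize}
\item[(F1).] $F$ is symmetric and positively homogeneous of degree one. Moreover, $F(\lambda)\le F(\lambda')$ whenever $\lambda,\lambda'\in\Gamma$ and $\lambda_i\le\lambda_i'$ for all $i$.
\item[(F2).] Either $F\ge0$ on $\Gamma$, or $-\one\in\Gamma$.
\item[(F3).] $e$ is an interior point of $\Gamma$, $F$ is smooth near $e$, and $\partial F/\partial\lambda_i(e)>0$ for all $i$.
\end{itemize}
Examples are the mean curvature, the speeds $\sigma_j^{1/j}$ and $\sigma_j/\sigma_{j-1}$ on the $j$-th G\aa rding cone for $j\le m$, and, for $k=1$, the speed $\big(\sum_{i<j}(\lambda_i+\lambda_j)^{-1}\big)^{-1}$ of Brendle--Huisken \cite{BH17}. After a change of the time unit, we assume $F(e)=\frac12$. Then $\CC=S^m\times\R^k$, with radius one, is a self-shrinker, which means that it solves
\begin{align}
F(\lambda)=\frac12\la X,\nu\ra. \label{E101}
\end{align}
The blowups of an $F$-flow at a point $(X_0,T)$ are the subsequential limits, as $\tau\to\infty$, of the rescaled flow
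\begin{align}
\Omega_\tau=e^{\tau/2}\left(\KK_{T-e^{-\tau}}-X_0\right). \label{E102}
\end{align}

For the mean curvature flow, cylindrical blowups are well understood. Colding--Ilmanen--Minicozzi \cite{CIM15} proved that the cylinders are isolated among self-shrinkers. Colding--Minicozzi \cite{CM15} proved that the axis of a cylindrical blowup does not depend on the subsequence, and they deduced the rectifiability of the singular set \cite{CM16}. These proofs use the Gaussian area, which is monotone by Huisken's formula \cite{Hu90}. More recently, Bamler--Lai \cite{BL1,BL2} recovered such results, for the mean curvature flow and for the Ricci flow, by a PDE--ODI principle which replaces the \L{}ojasiewicz inequality.

For nonlinear speeds, there is an extensive theory under convexity or concavity assumptions on $F$. It includes the contraction of convex hypersurfaces \cite{An94}, non-collapsing \cite{ALM13}, convexity estimates (e.g.,~\cite{ALM14}\cite{Ly22a}), and results on convex ancient solutions (e.g.,~\cite{Ly22b}\cite{CLV}). This theory can identify a blowup as a cylinder, but it does not compare the axes of different blowups. Moreover, no analogue of the Gaussian area is known for a general $F$. This leads to two basic questions: can a cylinder be a limit of other solutions of \eqref{E101}, and can the axis keep turning as $\tau\to\infty$? To our knowledge, both have remained open for general nonlinear speeds. We show that neither can happen.

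We call a domain $\delta$-cylindrical if, up to a rotation, its boundary is a $\delta$-small graph over $\CC$ in a region of size $\delta^{-1}$ (cf.~Definition~\ref{def:close}).

\begin{thm}[Main Theorem]\label{T100}
Let $F$ satisfy \emph{(F1)--(F3)}.
\begin{itemize}
\item[(a).] There exists $\hat\delta=\hat\delta(F,k)>0$ such that every properly embedded $\hat\delta$-cylindrical self-shrinker is a rotation of $S^m\times\R^k$.
\item[(b).] Let $\Omega_\tau$ be the rescaling \eqref{E102} of an $F$-flow. Suppose that along every sequence $\tau_i\to\infty$, a subsequence of $\Omega_{\tau_i}$ converges smoothly to a self-shrinker, and that one of these limits is $S^m\times\R^k$. Then $\Omega_\tau$ converges to this cylinder as $\tau\to\infty$. On each compact set, the graph function of $\partial\Omega_\tau$ and each of its derivatives are $O(\tau^{-1})$.
\end{itemize}
\end{thm}

In particular, the blowup is unique whenever all blowups are round cylinders. Theorem~\ref{T100} follows from the next result, in which no limit is assumed to be self-similar and $\delta$ does not depend on the length of the time interval.

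\begin{thm}[Stability of the axis]\label{T101}
For any $\ep>0$, there exists $\delta=\delta(\ep,F,k)>0$ such that the following holds. Let $\Omega_\tau$ be a rescaled $F$-flow which is $\delta$-cylindrical at every time $\tau$ in an interval $I$.
\begin{itemize}
\item[(a).] There is a single cylinder to which $\Omega_\tau$ is $\ep$-close for all $\tau\in I$.
\item[(b).] If $I=[0,\infty)$ or $I=(-\infty,0]$, there is a single cylinder such that, in any fixed ball, $\partial\Omega_\tau$ lies within distance $O(|\tau|^{-1})$ of it as $|\tau|\to\infty$.
\item[(c).] If $I=\R$, then $\partial\Omega_\tau$ is a round cylinder independent of $\tau$.
\end{itemize}
\end{thm}

\begin{proof}[Outline of the proof of Theorem~\ref{T101}]
There are three steps.

\textit{Step 1. The neck spreads outward.}

Let $x$ be the coordinate along the axis, and let $q_A(x)$ be the quadratic Jacobi field of $\CC$ associated with a symmetric matrix $A$. We trap $\partial\Omega_\tau$ between the graphs of $q_A\pm aW$, where $W\sim|x|^p$ and $p$ is large. The comparison principle shows that the trapping persists for a short time. Meanwhile, the dilation in \eqref{E102} enlarges the trapped region and reduces $a$ by a definite factor outside a compact set (cf.~Propositions~\ref{P301} and \ref{P302}).

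\textit{Step 2. The trapping error is of size $|A|^2$, and $\tr A$ decreases.}

By Step 1, the error cannot concentrate at infinity. After normalization, it converges to an eternal solution of an inhomogeneous linear equation, and we classify these solutions. The resulting law is $A'=-4\beta A^2$ to leading order, where $\beta=\partial F/\partial\lambda_1(e)$ (cf.~Proposition~\ref{P401}). Because $F$ is homogeneous, its second derivatives do not enter this law.

\textit{Step 3. The total rotation of the axis is small.}

The axis turns at a rate bounded by the trapping error. By Step 2, this rate is bounded by the decrease of a quantity close to $\tr A$, and hence it is summable.
\end{proof}

The main difficulty is the lack of regularity away from the center. Under (F1)--(F3), the flow may be degenerate parabolic away from the cylinder, and we have neither Brakke's theorem nor a pseudolocality theorem. We do not prove that the hypersurface is a graph, or that its curvature is bounded, in the large region of Step 1. Only its position is controlled there, and derivatives are taken on fixed compact sets.

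Several ingredients have precedents. Extending a neck along the soliton vector field is central to \cite{CIM15}, and to the work of Li--Wang \cite{LW} on Ricci shrinkers. The reduction to finitely many modes by means of polynomial approximations in \cite{BL1} is the closest earlier approach, and it relies on pseudolocality. Polynomially weighted sup norms were used for the semilinear heat equation in \cite{BK94}\cite{MZ97}, and the quadratic law for the neutral modes goes back to \cite{FK92}\cite{Ve93}. The combination of barriers with a linearized limit is in the spirit of Savin \cite{Sa07} and Sz\'ekelyhidi \cite{Sz20}.

As in \cite{CM16}, the control of the axis restricts the singular set.

\begin{cor}\label{C101}
For an $F$-flow on $[0,T)$, the set of points $X_0$ such that the rescaled flow at $(X_0,T)$ satisfies the hypotheses of Theorem~\ref{T100}\emph{(b)}, up to a rotation, is contained in countably many $k$-dimensional Lipschitz graphs.
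\end{cor}

Section 2 collects the definitions and the linear theory. Section 3 contains the barrier estimates, and Section 4 contains the blowup analysis near the center. The results stated above are proved in Section 5. We end with some remaining questions in Section 6.

\section{Preliminaries}

Throughout the paper, $C$ denotes a constant depending only on $F$ and $k$, unless stated otherwise. We write $\Psi(\delta)$ for a quantity which tends to $0$ as $\delta\to0$, at a rate depending only on $F$ and $k$. The norm of a matrix is the Hilbert--Schmidt norm.

All flows are smooth and properly embedded: the set $\bigcup_t\KK_t\times\{t\}$ is a closed domain in spacetime whose lateral boundary is smooth and transverse to the time slices. The principal curvatures lie in $\Gamma$, and are positive on the boundary of a ball. The rescaled flow \eqref{E102} has outer normal velocity $-F+\frac12\la X,\nu\ra$. Thus a self-shrinker, which we identify with the domain it bounds, is a stationary rescaled flow. Smooth convergence of domains means local smooth convergence with multiplicity one.

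We write $X=(y,x)\in\R^{m+1}\times\R^k$ and $\omega=y/|y|$, and define
\begin{align*}
U_R=\{|x|<R,\ |y|<R\},\qquad \CC_R=\CC\cap\{|x|\le R\}.
\end{align*}
The graph of a function $u(\omega,x)$ on $\CC$ is the hypersurface $\{|y|=1+u\}$.

\begin{defn}\label{def:close}
Let $S\in O(n+1)$. A domain $\Omega$ is \textbf{$\delta$-close} to the cylinder $S\CC$ if
\begin{align*}
S^{-1}\Omega\cap U_{1/\delta}=\{|y|\le1+u\}\cap U_{1/\delta}
\end{align*}
for a function $u$ with $\|u\|_{C^{[1/\delta]}(\CC_{1/\delta})}\le\delta$. It is \textbf{$\delta$-cylindrical} if this holds for some $S$.
\end{defn}

We start with the comparison with balls.

\begin{lem}\label{L201}
There exists $c_0=c_0(F)\ge1$ such that the following holds for any $F$-flow. If the open ball of radius $\rho$ around $X$ lies in $\Int\KK_{t_0}$, or in the complement of $\KK_{t_0}$, then the same is true at each time $t\ge t_0$ for the open ball of radius $\sqrt{\rho^2-2c_0(t-t_0)}$, as long as this radius is positive.
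\end{lem}

\begin{proof}
Choose $c_0>F(\one)$, and also $c_0>-F(-\one)$ if $-\one\in\Gamma$. By approximation, we may assume that the closed ball is initially disjoint from $\partial\KK_{t_0}$. At a first point of contact with the shrinking ball, of radius $\rho(t)$, the hypersurface moves toward $X$ with speed at least $c_0/\rho(t)$. For an interior ball we have $\lambda_i\le1/\rho(t)$ at this point, so the speed is $F(\lambda)\le F(\one)/\rho(t)$. For an exterior ball we have $\lambda_i\ge-1/\rho(t)$, so the speed is $-F(\lambda)<c_0/\rho(t)$ by (F1) and (F2). Both cases are impossible.
\end{proof}

\subsection*{Graphs over the cylinder}

We set $|u|_2=|u|+|\na u|+|\na^2u|$, a pointwise quantity. By Glaeser's theorem \cite{Gl63}, $F$ defines a smooth function of symmetric matrices near $\diag(e)$. By symmetry and Euler's identity, its derivative there is $\diag(\beta I_k,\frac1{2m}I_m)$, where $\beta=\partial F/\partial\lambda_1(e)>0$. The graph of $u$ is a rescaled flow if and only if
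\begin{align*}
\partial_\tau u=-VF+\frac12(1+u-x\cdot\na_xu),\qquad V=\sqrt{1+|\na_xu|^2+(1+u)^{-2}|\na_\omega u|^2}.
\end{align*}
To first order in $u$, the diagonal blocks of the Weingarten map are $-\na^2_xu$ and $(1-u)I_m-\na^2_\omega u$. Therefore, there is $\eta_0>0$ such that, where $|u|_2\le\eta_0$, the curvatures lie in $\Gamma$ and the equation reads
\begin{align}
\partial_\tau u=Lu+Q(u),\qquad L=\beta\Delta_x-\frac12x\cdot\na_x+\frac1{2m}\Delta_\omega+1. \label{E201}
\end{align}
Here $Q$ is a smooth function of $(\omega,u,\na u,\na^2u)$ which does not depend on $x$, and
\begin{align}
|Q(u)|\le C|u|_2^2. \label{E202}
\end{align}

The operator $L$ is symmetric with respect to $e^{-|x|^2/4\beta}dx\,d\omega$. A complete system of eigenfunctions is given by the products of Hermite polynomials of degree $j$ and spherical harmonics of degree $l$, with $L\varphi=\mu\varphi$ for
\begin{align*}
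\mu=1-\frac j2-\frac{l(l+m-1)}{2m}.
\end{align*}
Hence $\mu=0$ exactly when $(j,l)=(2,0)$ or $(1,1)$, and otherwise $|\mu|\ge\min\{\frac12,\frac1m\}\ge\frac1n$. The kernel is the direct sum of the spaces of functions
\begin{align*}
q_A(x)=\la Ax,x\ra-2\beta\tr A\qquad\text{and}\qquad\la Bx,\omega\ra,
\end{align*}
where $A$ is a symmetric $k\times k$ matrix and $B:\R^k\to\R^{m+1}$ is linear. We fix
\begin{align*}
\gamma=\frac1{2n}.
\end{align*}

Next, we compute the quadratic part of $Q(q_A)$. Write
\begin{align*}
F(\diag(Z,I_m))=\frac12+\beta\tr Z+\Theta(Z)+O(|Z|^3),
\end{align*}
where $\Theta$ is a quadratic form. If $u=u(x)$, $r=1+u$ and $g=I_k+\na u\otimes\na u$, then the principal curvatures are the eigenvalues of $-V^{-1}g^{-1}\na^2u$, together with $(rV)^{-1}$ repeated $m$ times. By homogeneity,
\begin{align*}
VF&=r^{-1}F\left(\diag(-r\,g^{-1/2}\na^2u\,g^{-1/2},I_m)\right)\\
&=\frac12-\frac u2+\frac{u^2}2-\beta\Delta u+\Theta(\na^2u)+O(|u|_2^3).
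\end{align*}
Consequently, in $C^\infty$ on any compact set,
\begin{align}
Q(q_A)=Q_2(A)+O(|A|^3),\qquad Q_2(A):=-\frac12q_A^2-4\Theta(A). \label{E203}
\end{align}

\begin{lem}\label{L202}
There exist $C_1=C_1(F,k)\ge1$ and polynomials $\psi_A(x)$ with $|\psi_A|\le C_1|A|^2(1+|x|^2)^2$ such that the following holds. Let $v$ be a smooth solution of $\partial_\tau v=Lv+Q_2(A)$ on $\CC\times\R$ with $|v|\le Ne^{\gamma|\tau|}(1+|x|)^N$ for some $N$. Then there are constant matrices $\hat A,\hat B$ such that
\begin{align*}
v=\psi_A-4\beta\tau\,q_{A^2}+q_{\hat A}+\la\hat Bx,\omega\ra.
\end{align*}
\end{lem}

\begin{proof}
Diagonalize $A$, so that $q_A=\sum a_i(x_i^2-2\beta)$. For $i\ne j$, the product $(x_i^2-2\beta)(x_j^2-2\beta)$ is a Hermite polynomial of degree four. Also,
\begin{align*}
(x_i^2-2\beta)^2=(x_i^4-12\beta x_i^2+12\beta^2)+8\beta(x_i^2-2\beta)+8\beta^2,
\end{align*}
where the first term is a Hermite polynomial of degree four. Thus $Q_2(A)+4\beta q_{A^2}$ is a combination of Hermite polynomials of degrees $0$ and $4$. Since $L$ is invertible on their span, we can solve $L\psi_A=-Q_2(A)-4\beta q_{A^2}$ with the stated bound.

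The function $w=v-\psi_A+4\beta\tau q_{A^2}$ solves $\partial_\tau w=Lw$ and satisfies a growth bound of the same form as $v$. Let $c(\tau)$ be its Gaussian inner product with an eigenfunction $\varphi$ of eigenvalue $\mu$. We test the equation with cutoffs of $\varphi$ and move both derivatives to the test function. The cutoff errors tend to zero because $w$ has polynomial growth, and we obtain $c(\tau)=e^{\mu\tau}c(0)$. If $\mu\ne0$, then $|\mu|>\gamma$ and hence $c\equiv0$. Therefore, $w$ is an element of the kernel independent of $\tau$.
\end{proof}

The functions $\la Bx,\omega\ra$ come from rotations. Let $O_B$ be the exponential of the skew-symmetric map $(y,x)\mapsto(Bx,-B^Ty)$. If an orthogonal map moves the axis of $\CC$ only slightly, then it is the product of some $O_B$, with $|B|$ small, and an element of $O(m+1)\times O(k)$. Let $u_B$ be the graph function of the image under $O_B$ of the graph of $u$. Differentiating in $s$ gives $\partial_su_{sB}=\la Bx,\omega\ra+O(|B||\na u_{sB}|)$ on compact sets, where the error is linear in $\na u_{sB}$ with smooth coefficients. Hence, for fixed $R$, if $|B|$ and $\|u\|_{C^4(\CC_{R+1})}$ are small, then
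\begin{align}
\|u_B-u-\la Bx,\omega\ra\|_{C^2(\CC_R)}\le C(R)|B|\left(|B|+\|u\|_{C^4(\CC_{R+1})}\right). \label{E204}
\end{align}

\section{Estimates on the outer region}

In this section, we use only the comparison principle. For a function $b(x)\ge0$ and a set $U$, we say that a domain $\Omega$ \textbf{lies within $b$ of $q_A$ on $U$} if
\begin{align*}
U\cap\Omega\subset\{|y|\le1+q_A+b\}\qquad\text{and}\qquad U\setminus\Int\Omega\subset\{|y|\ge1+q_A-b\}.
\end{align*}

We need constants $\kappa,\eta,h,p,a_0$, which depend only on $F$ and $k$ and are chosen in this order. The constant $\kappa\ge1$ is specified in Claim 2 below. Then $\eta\le\min\{\frac1{10},\frac1\kappa\}$ is taken small compared with $\eta_0$, and we set
\begin{align}
h=\frac\eta{8c_0},\qquad W(x)=(p^2+|x|^2)^{p/2},\qquad\text{where }p\ge6\text{ and }e^{ph/2}\ge200. \label{E301}
\end{align}
We also regard $W$ as a function of $|x|$. Uniformly in $p$, we have
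\begin{align}
|\na W|\le\tfrac12W,\qquad|\na^2W|\le nW,\qquad W\ge(1+|x|^2)^2. \label{E302}
\end{align}
For small $a>0$, define $R(a)$ by $aW(R(a))=\eta$, and set $R(0)=\infty$. Since $a\le R(a)^{-6}$, we can fix $a_0$ so small that $R(a_0)\ge100$ and
\begin{align}
|q_A|_2\le\frac\eta{10}\quad\text{on }\{|x|\le2R(a)\},\qquad\text{whenever }|A|^2\le a\le a_0. \label{E303}
\end{align}

\begin{defn}\label{def:trap}
A domain $\Omega$ is \textbf{$(A,a)$-trapped} if $|A|^2\le a\le a_0$ and $\Omega$ lies within $aW$ of $q_A$ on $U_{R(a)}$.
\end{defn}

An $(A,a)$-trapped domain is also $(A,a')$-trapped for $a\le a'\le a_0$. A $(0,0)$-trapped domain is the solid cylinder $\{|y|\le1\}$.

\begin{prop}\label{P301}
Let $\Omega_\tau$ be a rescaled $F$-flow such that $\Omega_0$ is $(A,a)$-trapped. Then for every $\tau\in[0,h]$ at which it is defined, $\Omega_\tau$ lies within $7aW(e^{-\tau/2}x)$ of $q_A$ on $U_{e^{\tau/2}(R(a)-1)}$.
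\end{prop}

\begin{proof}
The case $a=0$ follows by letting $a\to0$, so we assume $a>0$. Set $R=R(a)$, and let $U^\tau$ be the closure of $U_{e^{\tau/2}(R-1)}$.

\textbf{Claim 1.} $\Omega_\tau$ lies within $3\eta$ of $q_A$ on $U^\tau$.

\emph{Proof of Claim 1:} Consider the $F$-flow $\KK_t=\sqrt{-t}\,\Omega_{-\log(-t)}$ for $-1\le t\le-e^{-h}$. This time interval is shorter than $h$. By \eqref{E303}, $\KK_{-1}$ lies within $2\eta$ of the zero function on $U_R$. Take a point with $|x|,|y|\le R-1$ and $\big||y|-1\big|\ge\frac52\eta$. It is at distance at most $\frac12-\frac\eta2$ from the center of an open ball of radius $\frac12$ contained in $U_R\cap\{\big||y|-1\big|>2\eta\}$. Since
\begin{align*}
\sqrt{\tfrac14-2c_0h}=\tfrac12\sqrt{1-\eta}>\tfrac12-\tfrac\eta2,
\end{align*}
Lemma~\ref{L201} shows that this point stays on the same side of $\partial\KK_t$. Now we dilate by $e^{\tau/2}\le1+\eta/8$ and use \eqref{E303} again to obtain the claim.

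We define
\begin{align*}
b(x,\tau)=6a\,e^{\kappa\tau}W(e^{-\tau/2}x).
\end{align*}
Since $\kappa h\le\frac18$, we have $b\le7aW(e^{-\tau/2}x)\le7\eta$ on $U^\tau$. On the other hand, \eqref{E302} gives
\begin{align}
b\ge6aW(R-1)\ge6e^{-1/2}\eta>3\eta\qquad\text{when }|x|=e^{\tau/2}(R-1). \label{E304}
\end{align}

\textbf{Claim 2.} On $U^\tau$, the function $q_A+b$ is a strict supersolution of \eqref{E201}, and $q_A-b$ is a strict subsolution.

\emph{Proof of Claim 2:} Here the constants $C$ are independent of $\kappa$, $\eta$ and $p$. From \eqref{E302}, we have $|b|_2\le Cb$ and
\begin{align*}
|q_A|_2^2\le Ca(1+|x|^2)^2\le Cb.
\end{align*}
By \eqref{E303}, $|q_A\pm b|_2\le C\eta$, which is less than $\eta_0$ for small $\eta$. Thus \eqref{E202} gives $|Q(q_A\pm b)|\le Cb$. Moreover, $Lq_A=0$ and $(\partial_\tau+\frac12x\cdot\na_x)b=\kappa b$. It follows that
\begin{align*}
\pm\left[(\partial_\tau-L)(q_A\pm b)-Q(q_A\pm b)\right]\ge(\kappa-1)b-\beta\Delta b-Cb\ge(\kappa-C)b.
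\end{align*}
We choose $\kappa$ larger than the last constant $C$, and the claim follows.

At $\tau=0$, the set $U^0\cap\Omega_0$ lies in $\{|y|<1+q_A+b\}$. Suppose that the corresponding inclusion fails at some first time $\tau\le h$. Then $\partial\Omega_\tau$ touches the graph of $q_A+b$ from the inside. By Claim 1 and \eqref{E304}, the point of contact is in the interior of $U^\tau$. At this point the outer normals agree, and the ordered principal curvatures of $\partial\Omega_\tau$ are at least those of the graph. By (F1) and Claim 2, the outer normal velocity of $\partial\Omega_\tau$ is strictly smaller than that of the graph. This is impossible at a first contact.

The same argument, with all inequalities reversed, shows that $U^\tau\setminus\Int\Omega_\tau$ stays in $\{|y|>1+q_A-b\}$.
\end{proof}

At time $h$, the estimate of Proposition~\ref{P301} is better than the initial one far from the center. This gain survives a small change of the parameters.

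\begin{prop}\label{P302}
For any $N\ge1$, there exist $\Lambda=\Lambda(N)$ and $a_1=a_1(N)>0$ such that the following holds. Suppose that $\Omega_\tau$, $0\le\tau\le h$, is a rescaled $F$-flow and $\Omega_0$ is $(A,a)$-trapped with $0<a\le a_1$. Let $O\in O(n+1)$ and a symmetric matrix $A'$ satisfy $|O-I|+|A'-A|\le Na$. Then
\begin{align*}
O\Omega_h\cap U_{R(a/10)}\subset\{|y|<2\},
\end{align*}
and $O\Omega_h$ lies within $\frac a{10}W$ of $q_{A'}$ on $U_{R(a/10)}\cap\{|x|\ge\Lambda\}$.
\end{prop}

\begin{proof}
As $a\to0$, we have $aR(a)\to0$ and $R(a/10)/R(a)\to10^{1/p}<e^{h/2}$. Hence, for small $a$, every $X'=(y',x')\in U_{R(a/10)}$ has the property that $X=O^{-1}X'$ lies in $U_{e^{h/2}(R(a)-1)}$ and $|X-X'|\le\frac1{10}$. If $X'\in O\Omega_h$, then Proposition~\ref{P301} and \eqref{E303} give $|y|\le1+8\eta$, so $|y'|<2$. This is the first assertion.

For the second assertion, it remains to consider points with $|y'|<2$. For these, $|X-X'|\le Na(2+|x'|)$. The functions $q_A\pm7aW(e^{-h/2}x)$ are $1$-Lipschitz on the region under consideration, by \eqref{E302} and \eqref{E303}. Therefore, Proposition~\ref{P301} implies that $O\Omega_h$ lies within
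\begin{align*}
7aW(e^{-h/2}x)+CNa(1+|x|^2)
\end{align*}
of $q_{A'}$ on $U_{R(a/10)}$. As $|x|\to\infty$, the ratio of this function to $aW(x)$ tends to $7e^{-ph/2}<\frac1{10}$. This determines $\Lambda$.
\end{proof}

\section{Estimates on the inner region}

Throughout this section, $\Omega_\tau$ is a rescaled $F$-flow which is $\delta$-cylindrical for all $\tau\in I$, where $I$ is one of $[0,\tau^*]$, $[0,\infty)$, $(-\infty,0]$ and $\R$, and $\delta$ is small. We set $\tau_j=jh$ and $\JJ=\{j\in\Z\mid\tau_j\in I\}$. Let $d_j\in[1,\infty]$ be the distance from $j\in\JJ$ to $\Z\setminus\JJ$.

For $j\in\JJ$, we define
\begin{align*}
D_j=\inf\left\{a\mid S^{-1}\Omega_{\tau_j}\text{ is }(A,a)\text{-trapped for some }A\text{ and some }S\in O(n+1)\right\}.
\end{align*}
Taking $A=0$ and $a=\max\{\delta,\eta/W(1/\delta)\}$, we see that
\begin{align*}
\bar D:=\sup_jD_j\le\Psi(\delta).
\end{align*}
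Since the parameters range over a compact set and $U_R$ is open, the infimum is attained by some $(S_j,A_j)$. In particular, $|A_j|^2\le D_j$. We may multiply $S_j$ on the right by an element of $O(m+1)\times O(k)$, provided that we conjugate $A_j$ accordingly. We also define the envelope
\begin{align*}
G_j=\sup_{i\in\JJ}e^{-\gamma h|i-j|}D_i,
\end{align*}
which satisfies
\begin{align}
D_j\le G_j\le\bar D,\qquad G_i\le e^{\gamma h|i-j|}G_j. \label{E401}
\end{align}

For $\tau\in[\tau_j,\tau_j+h]\cap I$, Proposition~\ref{P301} shows that $\partial\Omega_\tau$ lies near $S_j\CC$ in a fixed large ball. Hence the axis of any cylinder to which $\Omega_\tau$ is $\delta$-close is within $\Psi(\delta)$ of the axis of $S_j\CC$. It follows that
\begin{align}
\Omega_\tau\text{ is }\Psi(\delta)\text{-close to }S_j\CC\qquad\text{for all }\tau\in[\tau_j,\tau_j+h]\cap I. \label{E402}
\end{align}

\begin{lem}\label{L401}
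If $\delta$ is small, the minimizers can be chosen so that $S_{j+1}=S_jO_{B_j}$ and
\begin{align}
|B_j|+|A_{j+1}-A_j|\le CG_j \label{E403}
\end{align}
whenever $j,j+1\in\JJ$.
\end{lem}

\begin{proof}
By \eqref{E402}, consecutive axes are $\Psi(\delta)$-close. Starting from $j=0$ and using the freedom in $O(m+1)\times O(k)$ in both directions, we arrange that $S_{j+1}=S_jO_{B_j}$ with $|B_j|\le\Psi(\delta)$.

Let $u$ and $u'$ be the graph functions of $S_j^{-1}\partial\Omega_{\tau_{j+1}}$ and $S_{j+1}^{-1}\partial\Omega_{\tau_{j+1}}$, so that $u=(u')_{B_j}$. On $\CC_1$, we have $|u-q_{A_j}|\le CD_j$ by Proposition~\ref{P301}, and $|u'-q_{A_{j+1}}|\le CD_{j+1}$ by definition. From \eqref{E204} and \eqref{E401}, we obtain
\begin{align*}
\sup_{\CC_1}\left|q_{A_{j+1}-A_j}+\la B_jx,\omega\ra\right|\le CG_j+\Psi(\delta)|B_j|.
\end{align*}
The left side is a norm of the pair $(A_{j+1}-A_j,B_j)$, so \eqref{E403} follows.
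\end{proof}

The matrices $A_j$ are determined only up to errors of size $G_j$, which is also the size of their increments. For this reason, we replace $\tr A_j$ by a quantity which is read directly from the hypersurface. Define
\begin{align*}
\YY(u)=\frac1{2|S^m|}\int_{S^m}\Delta_xu(\omega,0)\,d\omega.
\end{align*}
Then $\YY(q_A)=\tr A$ and $\YY(\la Bx,\omega\ra)=0$. Let $Y_j$ be the value of $\YY$ on the graph function of $S_j^{-1}\partial\Omega_{\tau_j}$.

\begin{prop}\label{P401}
For any $\theta>0$, there exist $\delta_1>0$ and $J\ge2$, depending only on $\theta$, $F$ and $k$, such that if $\delta\le\delta_1$ and $d_j\ge J$, then
\begin{align}
D_j&\le C_1|A_j|^2+\tfrac12G_j, \label{E404}\\
\left|Y_{j+1}-Y_j+4\beta h|A_j|^2\right|&\le\theta G_j, \label{E405}\\
|Y_j|&\le n\sqrt{G_j}. \label{E406}
\end{align}
Here $C_1$ is the constant in Lemma~\ref{L202}.
\end{prop}

\begin{proof}
We argue by contradiction. Suppose there is a sequence of flows, with $\delta\to0$, and of indices, with $d_j\to\infty$, for which one of the inequalities fails. To keep the notation light, we suppress the index of the sequence, and $o(1)$ refers to this sequence. After a translation in $\tau$ and a rotation, we may assume $j=0$ and $S_0=I$. Set $G=G_0$. If $G=0$, then all the quantities above vanish. Hence $G>0$, and $G\to0$. Since $|A_0|^2\le G$, we may assume
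\begin{align*}
G^{-1/2}A_0\to\bar A,\qquad|\bar A|\le1.
\end{align*}

By \eqref{E401} and \eqref{E403},
\begin{align}
|S_j-I|+|A_j-A_0|\le CGe^{\gamma|\tau_j|}. \label{E407}
\end{align}
Together with \eqref{E402}, this shows that $\partial\Omega_\tau$ is eventually the graph of a function $u$ over any compact subset of $\CC\times\R$, and that all spatial derivatives of $u$ tend to zero there. The same holds for the time derivatives by \eqref{E201}. We define
\begin{align*}
v=\frac{u-q_{A_0}}G.
\end{align*}

\textbf{Claim 1.} Along a subsequence, $v$ converges in $C^\infty_{\mathrm{loc}}(\CC\times\R)$ to
\begin{align}
v_\infty=\psi_{\bar A}-4\beta\tau\,q_{\bar A^2}+q_{\hat A}+\la\hat Bx,\omega\ra \label{E408}
\end{align}
for some constant matrices $\hat A,\hat B$.

\emph{Proof of Claim 1:} Fix a compact subset of $\CC\times\R$. For $\tau\in[\tau_j,\tau_{j+1}]$, Proposition~\ref{P301} shows that the graph function of $S_j^{-1}\partial\Omega_\tau$ differs from $q_{A_j}$ by at most $7Ge^{\gamma|\tau_j|}W$. By \eqref{E407}, replacing $A_j$ by $A_0$ causes an error of at most $CGe^{\gamma|\tau|}(1+|x|^2)$. Since the slopes of the graphs tend to zero, replacing $S_j$ by $I$ causes an error of at most $CGe^{\gamma|\tau|}(1+|x|)$. Thus, eventually,
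\begin{align}
|v|\le Ce^{\gamma|\tau|}W(x) \label{E409}
\end{align}
on our compact set, with $C$ independent of this set. Moreover,
\begin{align*}
\partial_\tau v=Lv+\frac{Q(u)-Q(q_{A_0})}G+\frac{Q(q_{A_0})}G.
\end{align*}
The middle term is a second order linear operator applied to $v$. Its coefficients tend to zero in $C^\infty_{\mathrm{loc}}$, because $u$ and $q_{A_0}$ do and $Q$ vanishes to second order. The last term tends to $Q_2(\bar A)$ by \eqref{E203}. By the interior Schauder estimates, a subsequence of $v$ converges smoothly to a solution of $\partial_\tau v_\infty=Lv_\infty+Q_2(\bar A)$ satisfying \eqref{E409}. Now Lemma~\ref{L202} applies.

\textbf{Claim 2.} The inequalities \eqref{E405} and \eqref{E406} eventually hold.

\emph{Proof of Claim 2:} We have $Y_0=\tr A_0+G\,\YY(v(\cdot,0))$. Hence $G^{-1/2}Y_0\to\tr\bar A$, and $|\tr\bar A|\le\sqrt k<n$. This gives \eqref{E406}. Next, $|B_0|\le CG$, so \eqref{E204} implies $Y_1=\YY(u(\cdot,h))+o(1)G$. From \eqref{E408},
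\begin{align*}
\frac{Y_1-Y_0}G\to\YY\big(v_\infty(\cdot,h)-v_\infty(\cdot,0)\big)=-4\beta h\tr\bar A^2=-4\beta h|\bar A|^2,
\end{align*}
which gives \eqref{E405}.

\textbf{Claim 3.} The inequality \eqref{E404} eventually holds.

\emph{Proof of Claim 3:} We absorb the kernel part of \eqref{E408} into the parameters by setting
\begin{align*}
S'=O_{G\hat B},\qquad A'=A_0+G\hat A,\qquad a'=\left(C_1|\bar A|^2+\tfrac14\right)G.
\end{align*}
We show that $(S')^{-1}\Omega_0$ is eventually $(A',a')$-trapped. First, $|A'|^2=(|\bar A|^2+o(1))G\le a'$.

Second, $S_{-1}^{-1}\Omega_{-h}$ is $(A_{-1},2G)$-trapped by \eqref{E401}. By \eqref{E407}, we have $|(S')^{-1}S_{-1}-I|+|A'-A_{-1}|\le NG$, with $N$ independent of the member of the sequence. We apply Proposition~\ref{P302} on $[-h,0]$ with $a=2G$. It gives a fixed $\Lambda$ such that $(S')^{-1}\Omega_0$ lies within $\frac G5W$ of $q_{A'}$ on $U_{R(G/5)}\cap\{|x|\ge\Lambda\}$. It also shows that $(S')^{-1}\Omega_0$ has no point with $|y|\ge2$ in $U_{R(G/5)}$.

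Third, in $\{|x|\le\Lambda,\ |y|<2\}$, the domain $(S')^{-1}\Omega_0$ is $\{|y|\le1+u'\}$, where by \eqref{E204} and \eqref{E408},
\begin{align*}
u'=u(\cdot,0)-G\la\hat Bx,\omega\ra+o(1)G=q_{A'}+G\psi_{\bar A}+o(1)G.
\end{align*}
Hence $|u'-q_{A'}|\le a'W$ there, by Lemma~\ref{L202} and \eqref{E302}.

Since $a'\ge G/5$, these three facts prove that $(S')^{-1}\Omega_0$ is $(A',a')$-trapped. By the definition of $D_0$,
\begin{align*}
D_0\le a'=C_1|A_0|^2+\left(\tfrac14+o(1)\right)G.
\end{align*}

Claims 2 and 3 contradict the choice of the sequence.
\end{proof}

From now on, we fix
\begin{align*}
\theta=\frac{\beta h}{4C_1}
\end{align*}
and the corresponding $J$, and we set $E_j=\bar D\,e^{-\gamma h(d_j-J)}$. Note that $\sum_jE_j\le C\bar D$, and that $E_j=0$ if $I=\R$. The next result takes the place of a monotonicity formula.

\begin{prop}\label{P402}
If $\delta$ is small and $d_j\ge J$, then
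\begin{align}
G_j\le\theta^{-1}(Y_j-Y_{j+1})+2E_j. \label{E410}
\end{align}
\end{prop}

\begin{proof}
We first show that
\begin{align}
G_j\le8C_1|A_j|^2+E_j. \label{E411}
\end{align}
We may assume $G_j>0$. As $D_i$ is bounded, there is an index $i$ with $G_j=e^{-\gamma h|i-j|}D_i$. If $d_i<J$, then $|i-j|\ge d_j-J$, and hence $G_j\le E_j$.

Suppose that $d_i\ge J$. By \eqref{E401}, every $l$ between $j$ and $i$ satisfies
\begin{align*}
G_l\le e^{\gamma h|l-j|}G_j=e^{-\gamma h|i-l|}D_i.
\end{align*}
In particular, $G_i=D_i$, so \eqref{E404} gives $D_i\le2C_1|A_i|^2$. Summing \eqref{E403} between $j$ and $i$, we obtain
\begin{align*}
|A_j-A_i|\le CD_i\le C|A_i|^2\le\tfrac12|A_i|
\end{align*}
for small $\delta$. Thus $G_j\le D_i\le8C_1|A_j|^2$, and \eqref{E411} is proved.

Combining \eqref{E405} and \eqref{E411}, we have
\begin{align*}
Y_j-Y_{j+1}\ge4\beta h|A_j|^2-\theta G_j\ge2\theta(G_j-E_j)-\theta G_j,
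\end{align*}
which is \eqref{E410}.
\end{proof}

\section{Proof of the main theorem}

We first establish the stability of the axis.

\begin{proof}[Proof of Theorem~\ref{T101}]
We use the notation of Section 4. The indices with $d_j\ge J$ form an interval. For $j_1<j_2$ in this interval, \eqref{E406} and \eqref{E410} give
\begin{align}
\sum_{j_1\le j<j_2}G_j\le C\left(\sqrt{G_{j_1}}+\sqrt{G_{j_2}}\right)+2\sum_{j_1\le j<j_2}E_j. \label{E501}
\end{align}
There are at most $2J$ other indices. Therefore,
\begin{align}
\sum_{j\in\JJ}G_j\le C\sqrt{\bar D}\le\Psi(\delta). \label{E502}
\end{align}

(a). Given two times in $I$, we translate the earlier one to $0$ and apply \eqref{E502} to the interval between them. By \eqref{E403} and \eqref{E402}, the cylinders to which the flow is $\delta$-close at these two times have axes within $\Psi(\delta)$ of each other. Hence the cylinder chosen at any one time is $\Psi(\delta)$-close to $\Omega_\tau$ at all times.

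(b). Suppose that $I=[0,\infty)$. By \eqref{E502}, $G_j\to0$. We set
\begin{align*}
T_j=\sum_{i\ge j}\left(G_i+e^{-\gamma hi}\right).
\end{align*}
Letting $j_2\to\infty$ in \eqref{E501}, we obtain for $j\ge J$ that
\begin{align*}
T_j\le C\sqrt{G_j}+Ce^{-\gamma hj}\le C\sqrt{T_j-T_{j+1}}.
\end{align*}
It follows that $T_{j+1}^{-1}-T_j^{-1}\ge C^{-1}$, and hence $T_j\le C/j$ for large $j$. By \eqref{E403}, $S_j$ converges to some $S_\infty$. Since $A_j\to0$, we also have
\begin{align*}
|S_j-S_\infty|+|A_j|+D_j\le CT_j\le C/j.
\end{align*}
As $R(D_j)\to\infty$, the conclusion follows from Proposition~\ref{P301}. For $I=(-\infty,0]$, we use the sums over $i\le j$ of $G_i+e^{-\gamma h|i|}$ in the same way.

(c). Here $E_j=0$, and $G_j\to0$ as $j\to\pm\infty$ by \eqref{E502}. Letting $j_1\to-\infty$ and $j_2\to\infty$ in \eqref{E501}, we find $G_j=0$ for all $j$. Thus each $\Omega_{\tau_j}$ is a solid cylinder. By Proposition~\ref{P301} with $a=0$, the flow is stationary.
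\end{proof}

\begin{proof}[Proof of Theorem~\ref{T100}]
A self-shrinker is a stationary rescaled flow on $\R$. Hence (a) follows from Theorem~\ref{T101}(c).

For (b), fix $\delta\le\hat\delta/4$. We claim that $\Omega_\tau$ is $\delta$-cylindrical for all large $\tau$. Otherwise, take $s_i\to\infty$ such that $\Omega_{s_i}$ converges to the cylinder, and let $s_i'$ be the infimum of the times after $s_i$ at which the flow is not $\delta$-cylindrical. Since the flow is smooth in $\tau$, for large $i$ the domain $\Omega_{s_i'}$ is $2\delta$-cylindrical but not $\frac\delta2$-cylindrical. A subsequence converges to a $4\delta$-cylindrical self-shrinker, which is a cylinder by (a). But then $\Omega_{s_i'}$ is $\frac\delta2$-cylindrical for large $i$ in this subsequence, a contradiction.

By Theorem~\ref{T101}(b), on each compact set $\partial\Omega_\tau$ lies within $O(\tau^{-1})$ of a fixed cylinder, which must be the limit of $\Omega_{s_i}$. As the claim holds for every small $\delta$, the convergence is smooth. The graph function $u$ is $O(\tau^{-1})$ on compact sets. By \eqref{E201}, it solves a homogeneous linear parabolic equation whose coefficients converge smoothly to those of $\partial_\tau-L$. The interior Schauder estimates give the same rate for its derivatives.
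\end{proof}

\begin{proof}[Proof of Corollary~\ref{C101}]
Fix a small $\ep=\ep(n)$ and the corresponding $\delta$ from Theorem~\ref{T101}. By Theorem~\ref{T100}(b), our set is the union over $l\in\mathbb N$ of the subsets $\mathcal S_l$ on which the rescaled flow is $\delta$-cylindrical for all $\tau\ge l$. For $X\in\mathcal S_l$, Theorem~\ref{T101}(a) gives a cylinder $S_X\CC$ to which the rescaled flow at $(X,T)$ is $\ep$-close for all $\tau\ge l$. We divide $\mathcal S_l$ into countably many pieces of diameter less than $e^{-l/2}$, on each of which the axes are within $\ep$ of a fixed $k$-plane $P$.

Let $X\ne X'$ lie in the same piece, and choose $\tau$ with $e^{-\tau/2}=|X'-X|$. At this time, the rescaled hypersurface based at $X$ is close both to $S_X\CC$ and to the translate of $S_{X'}\CC$ by the unit vector $(X'-X)/|X'-X|$. Hence this vector is within $C(n)\ep$ of $P$. For small $\ep$, the piece is therefore the graph of a $1$-Lipschitz function on a subset of $P$, and this function extends to a Lipschitz function on $P$.
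\end{proof}

\section{Further discussion}

For the mean curvature flow, Huisken's formula makes every blowup self-similar. In Theorem~\ref{T100}(b) this is a hypothesis, and we have not removed it. The proof uses it only to show that the rescaled flow eventually stays near the cylinders, and Theorem~\ref{T101} applies whenever this is known by other means. What we have not excluded for a general $F$ is a rescaled flow which leaves a neighborhood of the cylinders and comes back infinitely often. For speeds with a convexity estimate, we expect that this does not occur.

\begin{conj}
Suppose in addition that $F$ is smooth, positive and strictly increasing on an open convex cone $\Gamma$, and that it is either convex, or concave and inverse-concave. Consider a compact $F$-flow on $[0,T)$ for which $\lambda/|\lambda|$ stays in a compact subset of $\Gamma$. If one blowup at $(X_0,T)$ is a round cylinder, then it is the only blowup at this point.
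\end{conj}

It is also natural to consider speeds which are homogeneous of degree $\alpha\ne1$. After a normalization, the eigenvalues of the linearized operator become
\begin{align*}
1+\alpha-j-\frac{\alpha\,l(l+m-1)}m.
\end{align*}
When $\alpha\ge2$ is an integer, the kernel contains the Hermite polynomials of degree $\alpha+1$. Their Hessians are not constant, so the second derivatives of $F$ can enter the analogue of Lemma~\ref{L202}. We do not know whether the cylinder is rigid for every such speed.

\begin{thebibliography}{99}

\bibitem{An94} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space}, Calc. Var. Partial Differential Equations 2 (1994), 151--171.

\bibitem{ALM13} B. Andrews, M. Langford, J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 23--32.

\bibitem{ALM14} B. Andrews, M. Langford, J. McCoy, \emph{Convexity estimates for hypersurfaces moving by convex curvature functions}, Anal. PDE 7 (2014), 407--433.

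\bibitem{BL1} R. H. Bamler, Y. Lai, \emph{The PDE--ODI principle and cylindrical mean curvature flows}, preprint.

\bibitem{BL2} R. H. Bamler, Y. Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.

\bibitem{BH17} S. Brendle, G. Huisken, \emph{A fully nonlinear flow for two-convex hypersurfaces in Riemannian manifolds}, Invent. Math. 210 (2017), 559--613.

\bibitem{BK94} J. Bricmont, A. Kupiainen, \emph{Universality in blow-up for nonlinear heat equations}, Nonlinearity 7 (1994), 539--575.

\bibitem{CLV} A. Cogo, S. Lynch, O. Vi\v{c}\'anek Mart\'inez, \emph{Rotational symmetry of ancient solutions to fully nonlinear curvature flows}, preprint (2023).

\bibitem{CIM15} T. H. Colding, T. Ilmanen, W. P. Minicozzi II, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. Inst. Hautes \'Etudes Sci. 121 (2015), 363--382.

\bibitem{CM15} T. H. Colding, W. P. Minicozzi II, \emph{Uniqueness of blowups and \L{}ojasiewicz inequalities}, Ann. of Math. 182 (2015), 221--285.

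\bibitem{CM16} T. H. Colding, W. P. Minicozzi II, \emph{The singular set of mean curvature flow with generic singularities}, Invent. Math. 204 (2016), 443--471.

\bibitem{FK92} S. Filippas, R. V. Kohn, \emph{Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}, Comm. Pure Appl. Math. 45 (1992), 821--869.

\bibitem{Gl63} G. Glaeser, \emph{Fonctions compos\'ees diff\'erentiables}, Ann. of Math. 77 (1963), 193--209.

\bibitem{Hu90} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

\bibitem{LW} Y. Li, B. Wang, \emph{Rigidity of the round cylinders in Ricci shrinkers}, J. Differential Geom. 127 (2024).

\bibitem{Ly22a} S. Lynch, \emph{Convexity estimates for hypersurfaces moving by concave curvature functions}, Duke Math. J. 171 (2022).

\bibitem{Ly22b} S. Lynch, \emph{Uniqueness of convex ancient solutions to hypersurface flows}, J. Reine Angew. Math. 788 (2022).

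\bibitem{MZ97} F. Merle, H. Zaag, \emph{Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$}, Duke Math. J. 86 (1997), 143--195.

\bibitem{Sa07} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578.

\bibitem{Sz20} G. Sz\'ekelyhidi, \emph{Uniqueness of certain cylindrical tangent cones}, preprint (2020).

\bibitem{Ve93} J. J. L. Vel\'azquez, \emph{Classification of singularities for blowing up solutions in higher dimensions}, Trans. Amer. Math. Soc. 338 (1993), 441--464.

\end{thebibliography}

\end{document}
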